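\documentclass[reqno,oneside]{amsart}
\usepackage[a4paper, hmargin={3cm,3cm}]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\Dinf}{\ensuremath{(\mathrm{D}_\infty)}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\numberwithin{equation}{section}

\begin{document}

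\title{Eymard's problem and the failure of spectral synthesis for $\SL(3,\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A problem going back to Eymard's 1964 paper on the Fourier algebra asks whether, for every locally compact group $G$, each $u\in A(G)$ lies in the closure of $A(G)u$. This is known as Ditkin's condition at infinity. It follows from weak amenability and from the Approximation Property, and for discrete groups it is equivalent to spectral synthesis.

We answer the question in the negative. For $\Gamma=\SL(3,\Z)$ we construct $T\in C^*_r(\Gamma)$ and $u\in A(\Gamma)$ which have disjoint supports and satisfy $\la T,u\ra=1$. We also solve the problem for all connected groups: such a group satisfies Ditkin's condition at infinity if and only if it has the Approximation Property. For connected simple Lie groups this means real rank at most one.
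\end{abstract}
\maketitle

\section{Introduction}

By Fej\'er's theorem, a continuous function on the circle is a uniform limit of trigonometric polynomials which involve only the frequencies present in its Fourier series. Amenability, weak amenability \cite{CH} and the Approximation Property \cite{HKr} extend this theorem to larger and larger classes of groups. Each of them provides one summation method which works for all Fourier series at once. The following condition asks for much less. The method may depend on the series, and no bound is imposed on it.

\begin{defi}[\cite{Ey}]
A locally compact group $G$ satisfies \emph{Ditkin's condition at infinity}, abbreviated \Dinf, if every $u$ in the Fourier algebra $A(G)$ belongs to the norm closure of $A(G)u$.
\end{defi}

By the Hahn--Banach theorem, this is equivalent to Eymard's condition (H): every $T$ in the group von Neumann algebra $L(G)$ belongs to the weak$^*$-closure of $A(G)\cdot T$. A discrete group $\Gamma$ satisfies \Dinf{} exactly when \emph{spectral synthesis} holds for $A(\Gamma)$, that is, when each closed ideal of $A(\Gamma)$ consists of all the functions in $A(\Gamma)$ vanishing on some subset of $\Gamma$ (see \cite{KL1}).

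\begin{defi}[\cite{HKr}]
A locally compact group $G$ has the \emph{Approximation Property} (AP) if the constant function $1$ lies in the weak$^*$-closure of $A(G)$ in the space of Herz--Schur multipliers on $G$.
\end{defi}

The AP implies \Dinf. Whether \emph{every} locally compact group satisfies \Dinf{} is a question which goes back to \cite[Chapter~4]{Ey}; see \cite{KL1}, \cite{KL2}, \cite{AKT} and \cite{An} for later discussions. To our knowledge no counterexample has been found before. Our main result shows that the most familiar arithmetic groups are counterexamples. For $T\in L(\Gamma)$ we write $\hat T(g)=\la T\delta_e,\delta_g\ra$.

\begin{thmA}\label{thm:A}
Let $\Gamma$ be $\SL(3,\Z)$, $\Sp(2,\Z)$ or, more generally, an arithmetic subgroup of a connected almost $\Q$-simple algebraic group of $\Q$-rank at least two. There are $T\in C^*_r(\Gamma)$ and $u\in A(\Gamma)$ such that
\begin{equation}\label{eq:main}
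\hat T(g)u(g)=0\quad\text{for every }g\in\Gamma,\qquad\text{and}\qquad \la T,u\ra=1.
\end{equation}
\end{thmA}

Here and below, $\Sp(2,\cdot)$ consists of $4\times4$ matrices. It follows from \eqref{eq:main} that $\la T,vu\ra=0$ for finitely supported $v$, and hence for all $v\in A(\Gamma)$. Thus $\Gamma$ fails \Dinf{} and spectral synthesis, and $A(\Gamma)$ has no approximate identity, bounded or not. Moreover, $T$ does not lie in the weak$^*$-closed span of the unitaries $\lambda(g)$ which occur in its own Fourier series. So no summation method recovers $T$ from that series, even if the method is chosen to suit $T$.

The closest earlier results are the theorem of Lafforgue and de~la~Salle \cite{LS} that $\SL(3,\Z)$ lacks the AP, and its extension to all simple Lie groups of higher rank by Haagerup and de~Laat \cite{HL1}, \cite{HL2}. (For the sharp range of exponents in \cite{LS}, see \cite{LL}.) Failure of the AP obstructs the summation of Fourier series with \emph{operator} coefficients, see \cite{CN} and \cite{An}. It gives a version of \eqref{eq:main} in which $\hat T(g)$ and $u(g)$ are infinite matrices and only the trace of their product vanishes. In Theorem~\ref{thm:A} the coefficients are scalars, so that at every point one of the two must be exactly zero.

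Haagerup and Knudby \cite{HKn} proved that, among connected simple Lie groups, the weak Haagerup property singles out the same groups as weak amenability and the AP. We show that the dividing line does not move when the AP is weakened to \Dinf.

\begin{thmA}\label{thm:B}
A connected simple Lie group satisfies \Dinf{} if and only if its real rank is zero or one.
\end{thmA}

The center is allowed to be infinite. Using the description of the connected Lie groups with the AP by Haagerup, Knudby and de~Laat \cite{HKL}, we settle Eymard's problem for all connected groups.

\begin{thmA}\label{thm:C}
An almost connected locally compact group satisfies \Dinf{} if and only if it has the AP.
\end{thmA}

The proof of Theorem~\ref{thm:A} has three steps. We first build probability measures $\mu_k$ on disjoint finite sets $S_k\subseteq\Gamma$. They are products of averages over root subgroups, and consecutive ones are close when tested against multipliers. This step adapts the averaging scheme of Oppenheim \cite{Op}, which was carried over to $\Sp(2,\R)$ by de~Laat and de~la~Salle \cite{dLdS} and has its origin in the work of Lafforgue \cite{La}.

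Next we use random signs to obtain scalar functions $V_k$ for which $2^{-k}V_k$ is small in $A(\Gamma)$ while $2^kV_k(\mu_k-\mu_{k-1})$ is small in $C^*_r(\Gamma)$. Random signs play a similar part in Davie's Banach space without the approximation property \cite{Da}.

Finally, we let $u$ be a perturbation of $\sum_k2^{-k}V_k$ with many zeros in each $S_k$. We place $\hat T$ on these zeros in such a way that the large terms telescope. This step may be viewed as a finite analogue of the distribution $\delta'(u)$ in Malliavin's theorem \cite{Mal}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Ey} and \cite{KL2} for the Fourier algebra. It consists of the matrix coefficients of the left regular representation $\lambda$, and its dual is $L(G)$.

\begin{lem}\label{lem:perm}
Let $G$ be a locally compact group.
\begin{enumerate}
\item If $G$ has the AP, then $G$ satisfies \Dinf.
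\item If $G$ satisfies \Dinf, then so do its closed subgroups and its quotients by compact normal subgroups.
\end{enumerate}
\end{lem}
\begin{proof}
If $G$ has the AP, then $A(G)$ has an approximate identity by \cite[Theorem~1.11]{HKr}; see also \cite[Lemma~2.5]{HKn}. This gives (1).

For a closed subgroup $H$, restriction is a contractive homomorphism of $A(G)$ onto $A(H)$, see \cite{He}. For a compact normal subgroup $K$, the algebra $A(G/K)$ is isometrically the algebra of $K$-invariant functions in $A(G)$, and averaging over $K$ is a contractive $A(G/K)$-module projection onto it. These two facts give (2).
\end{proof}

Let $\Gamma$ be discrete. For finitely supported $f$ we put $\lambda(f)=\sum_gf(g)\lambda(g)$, so that $\la\lambda(f),u\ra=\sum_gf(g)u(g)$. Convolution is always written with $*$, and other products of functions are pointwise. We recall that $\|f*f'\|_A\le\|f\|_2\|f'\|_2$, and that extension by zero embeds $A(H)$ isometrically in $A(\Gamma)$ when $H$ is a subgroup. If $f,f'$ are real and finitely supported, then $\la T,f*v*f'\ra=\la\lambda(f)^*T\lambda(f')^*,v\ra$, and therefore
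\begin{equation}\label{eq:bimodule}
\|f*v*f'\|_A\le\|\lambda(f)\|\,\|v\|_A\,\|\lambda(f')\|,\qquad v\in A(\Gamma).
\end{equation}
If $\chi\colon H\to\Z$ is a homomorphism and $I\subseteq\Z$ is a finite interval, the $L^1$-estimate for the Dirichlet kernel gives
\begin{equation}\label{eq:dirichlet}
\|(1_I\circ\chi)v\|_A\le C\log(2+|I|)\,\|v\|_A,\qquad v\in A(H).
\end{equation}

Suppose now that $\Gamma$ is a discrete subgroup of a connected Lie group $G$. Give $G$ a right invariant Riemannian metric, let $|g|$ be the distance from $g$ to $e$, and put $\Gamma(r)=\{g\in\Gamma\mid |g|\le r\}$. The letter $C$ denotes constants which depend only on these data and may change from line to line. Since volumes in $G$ grow at most exponentially, $|\Gamma(r)|\le e^{Cr}$ for $r\ge1$. We use two known results. The first says that $G$ has finite asymptotic Assouad--Nagata dimension.

\begin{thm}[\cite{HP}]\label{thm:nagata}
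There are constants $m$ and $c$ such that, for every $r\ge1$, the group $G$ is covered by $m$ families of sets of diameter at most $cr$, and distinct sets in the same family are at distance greater than $2r$.
\end{thm}

\begin{thm}[\cite{TJ}]\label{thm:type}
For $2\le p<\infty$, finitely many operators $z_i$ in the Schatten class $S_p$ and independent uniform signs $\epsilon_i$, we have $\E\|\sum_i\epsilon_iz_i\|_p^2\le Cp\sum_i\|z_i\|_p^2$.
\end{thm}

A \emph{random sign} on a partition is a function which is constant on each cell, its values on the cells being independent uniform signs.

\begin{lem}\label{lem:chaos}
Let $r\ge1$, and let $f$ be supported in a set $S\subseteq\Gamma(r)$. Let $\epsilon_1,\dots,\epsilon_s$ be independent random signs on partitions $\mathcal P_1,\dots,\mathcal P_s$ of $S$, and let $\mathcal P$ be the common refinement of these partitions. Then
$$
\E\|\lambda(\epsilon_1\cdots\epsilon_sf)\|^2\le(Cr)^s\sum_{Y\in\mathcal P}\|\lambda(1_Yf)\|^2
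\le (Cr)^s\,\|f\|_1\max_{Y\in\mathcal P}\|1_Yf\|_1 .
$$
\end{lem}
\begin{proof}
Let $z$ be in the span of $\lambda(\Gamma(r))$, and let $\Pi$ be the projection of $\ell^2(\Gamma)$ onto $\ell^2(\Gamma(cr))$. A subset of $\Gamma$ of diameter at most $cr$ lies in a right translate of $\Gamma(cr)$, and $z$ commutes with right translations. Hence $\|z\xi\|\le\|z\Pi\|\|\xi\|$ when $\xi$ is supported in such a set. Vectors whose supports are more than $2r$ apart have orthogonal images under $z$. By Theorem~\ref{thm:nagata} we obtain $\|z\|\le m\|z\Pi\|$.

Put $p=2+\log|\Gamma(cr)|\le Cr$. The rank of $\Pi$ is at most $e^p$, so
$$
m^{-1}\|z\|\le\|z\Pi\|_p\le e\|z\|.
$$
For $s=1$ the first inequality of the lemma now follows from Theorem~\ref{thm:type}. For general $s$ it follows by integrating over one $\epsilon_j$ at a time. The second inequality holds because $\|\lambda(1_Yf)\|\le\|1_Yf\|_1$.
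\end{proof}

\section{Groups of rank two}\label{sec:rank2}

In this section and the next, $G$ is a connected Lie group with Lie algebra $\mf{sl}(3,\R)$ or $\mf{sp}(2,\R)$. We put $n=3$ in the first case and $n=4$ in the second.

\subsection{Preparations}
Number the $2n$ roots in their cyclic order in the plane, with indices modulo $2n$. When $n=4$, let the odd indices correspond to the long roots. Let $X_1,\dots,X_{2n}$ be the root vectors of a Chevalley basis, fix an integer $q\ge1$, and put
$$
x_i(t)=\exp(qtX_i),\qquad \Gamma=\Gamma_q=\la x_1(1),\dots,x_{2n}(1)\ra\subseteq G.
$$
The group $\Ad(\Gamma)$ preserves the integral span of the Chevalley basis, and $\Ad$ has discrete kernel. Hence $\Gamma$ is discrete. Conjugation by the split torus shows that
\begin{equation}\label{eq:log}
|x_i(t)|\le C\log(2+|t|).
\end{equation}
Theorems~\ref{thm:A}--\ref{thm:C} will be derived from the following result, which is proved in Section~\ref{sec:construction}.

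\begin{thm}\label{thm:core}
There are $T\in C^*_r(\Gamma_q)$ and $u\in A(\Gamma_q)$ which satisfy \eqref{eq:main}.
\end{thm}

Define \emph{heights} by $(h_1,\dots,h_n)=(1,2,1)$ or $(1,2,3,1)$, and $h_{i+n}=h_i$. The indices $1,n,n+1,2n$ of height one are called \emph{simple}. A \emph{window} is a set $W_j=\{j,j+1,\dots,j+n-1\}$. Its \emph{ends} are $j$ and $j+n-1$, and its other elements form its \emph{interior} $W_j^\circ$. The roots in a window form a positive system, whose simple roots are the ends. For $t\in\Z^{2n}$ put
\begin{align*}
P(t)&=x_1(t_1)\cdots x_n(t_n)\cdot x_{n+1}(t_{n+1})\cdots x_{2n}(t_{2n}),\\
P'(t)&=x_n(t_n)\cdots x_1(t_1)\cdot x_{2n}(t_{2n})\cdots x_{n+1}(t_{n+1}).
\end{align*}
The windows $W_1,\dots,W_{n+1}$ are called \emph{straight}. They occupy consecutive positions in $P$. The remaining windows are called \emph{reversed}. They occupy consecutive positions in $P'$, in decreasing cyclic order. We write $P_W=P$ if $W$ is straight and $P_W=P'$ if $W$ is reversed.

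We need three standard consequences of Chevalley's commutator formula (see \cite[\S3]{St}). They hold regardless of the center of $G$, since the roots of a window generate a simply connected nilpotent group.

\begin{enumerate}
\item[(R1)] The group $H_W$ generated by the $x_i(1)$, $i\in W$, is nilpotent. For any ordering of $W$, each of its elements is uniquely a product $\prod_{i\in W}x_i(t_i)$ with $t_i\in\Z$. If $i$ is an end of $W$, then $t_i$ does not depend on the ordering and defines a homomorphism $H_W\to\Z$.
\item[(R2)] The maps $P$ and $P'$ are injective with the same range, and $P'(t)=P(t+Q(t))$ for a polynomial map $Q$. Every monomial $t_{i_1}\cdots t_{i_s}$ in the coordinate $Q_i$ satisfies $s\ge2$ and $h_{i_1}+\dots+h_{i_s}=h_i$. In particular $Q_i=0$ when $i$ is simple.
\item[(R3)] Suppose that $n=3$, or that $n=4$ and $j$ is odd. Put $y_l=x_{j+l-1}(1)$ for $1\le l\le n$. Then $y_1,\dots,y_{n-1}$ generate an abelian group normalized by $y_n$, and there are nonzero integers $c_l$, with $c_1=1$, such that
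$$
y_n^ty_1y_n^{-t}=\prod_{l=1}^{n-1}y_l^{c_lt^{l-1}},\qquad t\in\Z.
$$
\end{enumerate}

\subsection{Averages over a window}
For a finite interval $J\subseteq\Z$ put $m_J(z)=|J|^{-1}\sum_{t\in J}z^t$. The next lemma says that averaging over the ends of a window allows us to move the averages in its interior. Estimates of this kind are central in \cite{Op} and \cite{dLdS}. We prove the version that we need.

\begin{lem}\label{lem:window}
Let $y_1,\dots,y_n$ be as in \textup{(R3)}, regarded as unitaries on $\ell^2(\Gamma)$. Let $J_l,J'_l\subseteq\Z$ be finite intervals with $J_1=J_1'$ and $J_n=J_n'$. Suppose that $\eta>0$ and the integer $N$ satisfy
\begin{enumerate}
\item $\eta^{-1}\le N\le|J_n|$,
\item $\ell_l:=\min(|J_l|,|J'_l|)\ge\eta^{-1}N^{l-1}$ for $1\le l<n$,
\item $J_l\cup J'_l\subseteq[-\Delta_l,\Delta_l]$ for $1<l<n$, where $\Delta_l=\eta\,\ell_1N^{l-1}$.
\end{enumerate}
Then
$$
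\big\|m_{J_1}(y_1)\cdots m_{J_n}(y_n)-m_{J'_1}(y_1)\cdots m_{J'_n}(y_n)\big\|\le C\eta^{1/6}.
$$
The same holds when the factors in both products are written in the opposite order.
\end{lem}
\begin{proof}
The last assertion follows by taking adjoints and reflecting the intervals. We may assume that $\eta$ is small. Changing one interval at a time, we may also assume that $J_l=J_l'$ for all $l$ except one index $i$ with $1<i<n$. Put $K=\eta^{-1/6}$ and $w=y_n$.

The difference to be estimated is $f(y_1,\dots,y_{n-1})m_{J_n}(w)$ for a trigonometric polynomial $f$. Write the points of the torus as $(e^{2\pi\sqrt{-1}\theta_l})_{l<n}$ with $-\frac12\le\theta_l<\frac12$, and let
$$
\Omega=\big\{\theta\ \big|\ |\theta_l|\le K/\ell_l\text{ for all }l<n,\ \ |\theta_i|\ge 1/(K\Delta_i)\big\}.
$$
At the angle $\theta_l$ we have $|m_J|\le(2|J||\theta_l|)^{-1}$, and at the angle $\theta_i$ we have $|m_{J_i}-m_{J_i'}|\le4\pi\Delta_i|\theta_i|$. Thus $|f|\le4\pi/K$ outside $\Omega$. Let $p$ be the joint spectral projection of $\Omega$. Since $J_n$ is a disjoint union of intervals $J$ with $N\le|J|\le2N$, it suffices to prove that $\|p\,m_J(w)\|^2\le C\eta^{1/3}$ for such $J$.

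For $\theta\in\Omega$ consider the real polynomial $\phi_\theta(t)=\sum_{l<n}c_l\theta_lt^{l-1}$. By (R3), the projection $p_t=p\,w^tpw^{-t}$ is the spectral projection of a subset of
$$
\{\theta\in\Omega\mid \operatorname{dist}(\phi_\theta(t),\Z)\le K/\ell_1\}.
$$
Fix $\theta\in\Omega$. For $|t|\le2N$, condition (2) gives $|\phi_\theta(t)|\le CK\eta<\frac12$, so the distance above equals $|\phi_\theta(t)|$. The polynomial $s\mapsto\phi_\theta(2Ns)$ has degree at most two, and its coefficient of $s^{i-1}$ has modulus at least $N^{i-1}/(K\Delta_i)=(K\eta\ell_1)^{-1}$. If it is bounded by $K/\ell_1$ on a subinterval of $[-1,1]$ of length $\rho$, then Lagrange interpolation bounds its coefficients by $CK/(\ell_1\rho^2)$. Hence $\rho\le CK\eta^{1/2}=C\eta^{1/3}$. The set where it is bounded by $K/\ell_1$ consists of at most two intervals. Counting integer points, we conclude that
$$
\sum_{|t|\le2N}p_t\le 2+CN\eta^{1/3}\le CN\eta^{1/3}.
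$$
Now $m_J(w)m_J(w)^*=\sum_{|t|\le2N}a_tw^t$ with $0\le a_t\le1/N$, and $pw^tp=p_tw^tp_{-t}$. For a unit vector $\xi$, the Cauchy--Schwarz inequality gives
$$
\|m_J(w)^*p\,\xi\|^2\le\frac1N\sum_{|t|\le2N}\|p_{-t}\xi\|\|p_t\xi\|\le\frac1N\sum_{|t|\le 2N}\|p_t\xi\|^2\le C\eta^{1/3}.\qedhere
$$
\end{proof}

\subsection{A chain of boxes}\label{sec:chain}
Fix the constants
$$
\delta=\frac1{12},\qquad\kappa=\frac{\delta}{12},\qquad d=\sum_{i=1}^n(h_i-\delta),
$$
and define $L_k$, $k\in\Z$, by
\begin{equation}\label{eq:L}
2^k=L_k^{d/2+\kappa}.
\end{equation}
The ratio $L_{k+1}/L_k$ is constant and exceeds $2^{1/4}$. The sum of $h_i-\delta$ over any window, or over its complement, is $d$.

Let $(j_k)_{k\in\Z}$ be a periodic sequence with period
$$
(2,1,2,3,4,3,5,6)\quad\text{if }n=3,\qquad(3,1,3,5,3,7)\quad\text{if }n=4,
$$
and put $W^k=W_{j_k}$. The corresponding interiors are
\begin{align*}
&\{3\},\{2\},\{3\},\{4\},\{5\},\{4\},\{6\},\{1\}&&\text{if }n=3,\\
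&\{4,5\},\{2,3\},\{4,5\},\{6,7\},\{4,5\},\{8,1\}&&\text{if }n=4.
\end{align*}
Every index occurs in this list, and consecutive interiors are disjoint. Except for $W_1$ and $W_{n+1}$, the interiors consist of simple indices. Neither $W_1$ nor $W_{n+1}$ is next to a reversed window in the sequence.

At step $k$ we move the coordinates in the interior of $W^k$. Define
$$
R_{k,i}=\begin{cases}
R_{k-1,i}&\text{if }i\notin(W^k)^\circ,\\
-L_k^{1+2\delta}&\text{if }i\in(W^k)^\circ\text{ and }(i,j_{k+1})\in\{(n,1),(n+1,n+1)\},\\
L_k^{h_i-\delta}&\text{otherwise,}
\end{cases}
$$
and let
$$
I_{k,i}=\Z\cap R_{k,i}\cdot[40,41],\quad I^+_{k,i}=\Z\cap R_{k,i}\cdot[39,42],\quad B_k=\prod_iI_{k,i},\quad B_k^+=\prod_iI^+_{k,i}.
$$
From now on we consider only large $k$. Call $i$ \emph{wide} at time $k$ if $R_{k,i}<0$. Then $|R_{k,i}|$, $|I_{k,i}|$ and $|I^+_{k,i}|$ are comparable to $L_k^{1+2\delta}$ if $i$ is wide, and to $L_k^{h_i-\delta}$ if not. Inspection of the period shows that $n$ is wide exactly when $1\in\{j_k,j_{k+1}\}$, and $n+1$ is wide exactly when $n+1\in\{j_k,j_{k+1}\}$. No other index is ever wide. In particular, an index which is wide at time $k$ belongs to both $W^k$ and $W^{k+1}$.

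Since $2^{(1-\delta)/4}>42/39$, a coordinate never returns to an interval that it has left:
\begin{equation}\label{eq:fresh}
I^+_{l,i}\cap I^+_{l',i}=\emptyset\quad\text{if }i\in(W^k)^\circ\text{ for some }k\text{ with }l<k\le l'.
\end{equation}

Put $S_k=P'(B_k)$ if $W^k$ or $W^{k+1}$ is reversed, and $S_k=P(B_k)$ otherwise. Let $\mu_k=|S_k|^{-1}1_{S_k}$.

\begin{lem}\label{lem:boxes}
For all large $k$ the following hold.
\begin{enumerate}
\item $S_k\subseteq P(B_k^+)$. In particular, the sets $S_k$ are pairwise disjoint.
\item The $\ell^1$-distance from $\mu_k$ to the uniform probability measure on $P(B_k)$ is at most $CL_k^{-\delta}$.
\item Let $J$ be a set of indices. For each $i\in J$ prescribe the $i$'th coordinate of either $P^{-1}(g)$ or $(P')^{-1}(g)$. The set of $g$ with these coordinates has $\mu_k$-measure at most $C\prod_{i\in J}L_k^{-(h_i-\delta)}$.
\end{enumerate}
\end{lem}
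\begin{proof}
For the inclusion in (1), and for (2), we may suppose that $S_k=P'(B_k)$. Then no index is wide. By (R2), for $t\in B_k$ we have
$$
|Q_i(t)|\le CL_k^{h_i-2\delta}\le CL_k^{-\delta}|I_{k,i}|.
$$
So the injective map $t\mapsto t+Q(t)$ takes $B_k$ into $B_k^+$, and it takes all but a proportion $CL_k^{-\delta}$ of $B_k$ into $B_k$. Disjointness follows from \eqref{eq:fresh}.

For (3), write $g=P(t)$ or $g=P'(t)$ with $t$ uniformly distributed in $B_k$. By (R2), either $i$'th coordinate of $g$ is the sum of $t_i$ and a function of the $t_l$ with $h_l<h_i$. Reveal the $t_i$ in order of increasing height. The condition at $i\in J$ then has conditional probability at most $|I_{k,i}|^{-1}$.
\end{proof}

For $l\in\{k-1,k\}$, let $\nu_{k,l}$ be the uniform probability measure on the set of products $\prod_{i\in W^k}x_i(t_i)$ with $t_i\in I_{l,i}$, the factors being ordered as in $P_{W^k}$.

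\begin{prop}\label{prop:step}
We have $\|\lambda(\nu_{k,k}-\nu_{k,k-1})\|\le CL_k^{-\delta/6}$.
\end{prop}
\begin{proof}
Write $L=L_k$. Condition (R3) applies to $W^k$, and the intervals at its two ends do not change at step $k$. We verify the hypotheses of Lemma~\ref{lem:window} with $\eta=CL^{-\delta}$ and $C$ large. The symbol $\asymp$ means equality up to bounded factors.

Suppose that $j_k=1$ or $j_k=n+1$, and take $N=|J_n|$. For $1<l<n$, the lengths of $J_l$ and $J_l'$ and the absolute values of their elements are $\asymp L^{l-\delta}$. If $j_k=1$, then $\ell_1\asymp L^{1-\delta}$ and $N\asymp L^{1+2\delta}$. If $j_k=n+1$, then $\ell_1\asymp L^{1+2\delta}$ and $N\asymp L^{1-\delta}$. In both cases (1) is clear, and (2) holds since $N^{l-1}/\ell_l\le CL^{5\delta-1}$. As $l\le3$, we have $L^l\le C\ell_1N^{l-1}$ for $1<l<n$, which gives (3).

In all other cases the interior indices are simple, and we take $N=\lfloor L^{1/3}\rfloor$. Every interval has length at least $L^{1-\delta}/C$. This gives (1), and it gives (2) because $\frac23+\delta\le1-\delta$. The interior intervals lie in $[-CL^{1+2\delta},CL^{1+2\delta}]$. Since $-\delta+(1-\delta)+\frac13=1+2\delta$, condition (3) holds as well.
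\end{proof}

We will need a third window $\tilde W^k$ at each time $k$. If $n=4$, let $\tilde W^k=W_2$. If $n=3$, let $\tilde W^k$ be one of $W_2,W_3$ which differs from both $W^k$ and $W^{k+1}$. This is impossible only when $\{j_k,j_{k+1}\}=\{2,3\}$. Then no index is wide, and we let $\tilde W^k=W_1$. In every case the following holds.
\begin{enumerate}
\item[(W)] The window $\tilde W^k$ is straight and contains every index which is wide at time $k$. Its interior contains neither $(W^k)^\circ$ nor $(W^{k+1})^\circ$.
\end{enumerate}

\section{An operator and a function with disjoint supports}\label{sec:construction}

We write $X\lesssim Y$ if $X\le C(\log L_k)^CY$ for all large $k$. By \eqref{eq:log}, all the functions to which we apply Lemma~\ref{lem:chaos} are supported in $\Gamma(C\log L_k)$.

\subsection{Random patterns}
Let $W$ be $W^k$ or $\tilde W^k$. Factor
$$
P_W(t)=a(t)\,h(t)\,c(t),
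$$
where $h(t)\in H_W$ is the product of the factors with index in $W$, and $a(t)$ and $c(t)$ are the products of the factors to the left and to the right of these. Put $\mathcal A=a(B_k^+)$ and $\mathcal C=c(B_k^+)$. By (R1) and (R2), multiplication is injective on $\mathcal A\times H_W\times\mathcal C$. No index outside $W$ is wide, so
\begin{equation}\label{eq:AC}
|\mathcal A||\mathcal C|\le CL_k^d.
\end{equation}

Let $D(\rho)$ be the ball of radius $\rho$ in $H_W$ for the generators $x_i(1)$, $i\in W$. Take $\rho=\lceil L_k^4\rceil$ and put
$$
v_0=|D(\rho)|^{-1}\,1_{D(2\rho)}*1_{D(\rho)}.
$$
Then $0\le v_0\le1$, and $v_0=1$ on $D(\rho)$. Since $H_W$ is nilpotent, $|D(\rho)|$ is comparable to a power of $\rho$ by \cite{Ba}. Hence $\|v_0\|_A\le(|D(2\rho)|/|D(\rho)|)^{1/2}\le C$. Let $v$ be the product of $v_0$ and the indicator function of the set where $t_i\in I^+_{k,i}$ for both ends $i$ of $W$. By (R1) and \eqref{eq:dirichlet}, $\|v\|_A\lesssim1$.

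\begin{defi}
A \emph{pattern of type} $(k,W)$ is a random function $\sigma=\epsilon*v*\epsilon'$ on $\Gamma$. Here $\epsilon$ and $\epsilon'$ are supported on $\mathcal A$ and $\mathcal C$ respectively, and all their values on these sets are independent uniform signs.
\end{defi}

Thus $\sigma(ahc)=\epsilon(a)v(h)\epsilon'(c)$ on $\mathcal AH_W\mathcal C$, and $\sigma$ vanishes elsewhere. The coordinates of points of $B^+_{k-1}\cup B_k^+$ are $O(L_k^3)$, so for large $k$ we have
\begin{equation}\label{eq:pattern}
\sigma(P_W(t))=\epsilon(a(t))\,\epsilon'(c(t))
\end{equation}
for $t\in B_k^+$. If $W=W^k$, this also holds for $t\in B^+_{k-1}$, because only interior coordinates move at step $k$.

\begin{lem}\label{lem:support}
A pattern of type $(k,W^k)$ is given by \eqref{eq:pattern} on $S_{k-1}\cup S_k$ and vanishes on every other $S_l$. A pattern of type $(k,\tilde W^k)$ is given by \eqref{eq:pattern} on $S_k$ and vanishes on every other $S_l$.
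\end{lem}
\begin{proof}
That \eqref{eq:pattern} applies on the stated sets follows from Lemma~\ref{lem:boxes}(1) for a straight window, and from the definition of $S_{k-1}$ and $S_k$ for a reversed window.

Let $\sigma$ have type $(k,W)$, and suppose that $\sigma(g)\ne0$ for some $g\in S_l$. Write $g=P(t)$ with $t\in B_l^+$. Let $i\notin W^\circ$, and if $W$ is reversed assume also that $i$ is simple. By (R2), $t_i$ is the $i$'th coordinate of $P_W^{-1}(g)$. The definition of $\sigma$ therefore gives $t_i\in I^+_{k,i}$, so
\begin{equation}\label{eq:meet}
I^+_{k,i}\cap I^+_{l,i}\ne\emptyset.
\end{equation}
Suppose that $W=W^k$. If $l>k$, take $i\in(W^{k+1})^\circ$, and if $l<k-1$, take $i\in(W^{k-1})^\circ$. These choices are allowed by the properties of the period listed in Section~\ref{sec:chain}, and \eqref{eq:meet} contradicts \eqref{eq:fresh}. If $W=\tilde W^k$, use (W) to choose $i\notin W^\circ$ in $(W^{k+1})^\circ$ when $l>k$, and in $(W^k)^\circ$ when $l<k$. This gives the same contradiction.
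\end{proof}

The next proposition contains all the norm estimates. What matters is that the decay in (2) and (3) is faster than the growth in (1).

\begin{prop}\label{prop:estimates}
\mbox{}
\begin{enumerate}
\item If $\sigma$ has type $(k,W^k)$ or $(k,\tilde W^k)$, then $\E\|\sigma\|_A\lesssim L_k^{d/2}$.
\item If $\sigma$ has type $(k,W^k)$, then $\E\|\lambda(\sigma(\mu_k-\mu_{k-1}))\|\lesssim L_k^{-d/2-\delta/6}$.
\item Let $\sigma_1,\dots,\sigma_s$, where $s\le5$, be independent patterns with types among $(k,W^k)$, $(k+1,W^{k+1})$ and $(k,\tilde W^k)$. If at least two types occur, then
$$
\E\|\lambda(\sigma_1\cdots\sigma_s\,\mu_k)\|\lesssim L_k^{-d/2-1/3}.
$$
\end{enumerate}
\end{prop}
\begin{proof}
Write $L=L_k$.

(1) Lemma~\ref{lem:chaos}, applied to partitions into points, gives $\E\|\lambda(\epsilon)\|\lesssim|\mathcal A|^{1/2}$ and $\E\|\lambda(\epsilon')\|\lesssim|\mathcal C|^{1/2}$. Now use independence, \eqref{eq:bimodule} and \eqref{eq:AC}.

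(2) Put $W=W^k$. For $l\in\{k-1,k\}$, let $\mu_l'$ be the uniform probability measure on $P_W(B_l)$. On the supports of $\mu_l$ and $\mu'_l$, formula \eqref{eq:pattern} expresses $\sigma$ as a product of two independent random signs. The cells of the common refinement of their partitions are cut out by the sets $aH_Wc$. We have
$$
\mu'_k-\mu'_{k-1}=\frac1M\sum_{a\in a(B_k),\ c\in c(B_k)}\delta_a*(\nu_{k,k}-\nu_{k,k-1})*\delta_c,
$$
where $M=\prod_{i\notin W}|I_{k,i}|\ge L^d/C$ is the number of terms. Lemma~\ref{lem:chaos} and Proposition~\ref{prop:step} give
$$
\E\|\lambda(\sigma(\mu'_k-\mu'_{k-1}))\|^2\lesssim M^{-1}L^{-\delta/3}\lesssim L^{-d-\delta/3}.
$$
If $W$ is reversed, then $\mu'_l=\mu_l$ and we are done. If $W$ is straight, Lemma~\ref{lem:boxes} shows that $\|\mu_l-\mu_l'\|_1\le CL^{-\delta}$ and that $\mu_l(aH_Wc)\le CL^{-d}$. The latter bound holds for $\mu_l'$ too. The second inequality of Lemma~\ref{lem:chaos} gives
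$$
\E\|\lambda(\sigma(\mu_l-\mu'_l))\|^2\lesssim L^{-d-\delta},
$$
and (2) follows.

(3) By Lemma~\ref{lem:support}, on $S_k$ the function $\sigma_1\cdots\sigma_s$ is a product of $2s$ independent random signs. Two different windows $W$ and $W'$ occur. On a cell of the common refinement, the coordinates of $P_W^{-1}(g)$ outside $W$ and the coordinates of $P_{W'}^{-1}(g)$ outside $W'$ are constant. These indices include the complement of $W$ and at least one more index. By Lemma~\ref{lem:boxes}(3), every cell has $\mu_k$-measure at most $CL^{-d-(1-\delta)}$. Since $(1-\delta)/2>1/3$, the result follows from Lemma~\ref{lem:chaos}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}
It remains to arrange the exact cancellation. For this we use one function of five signs.

\begin{lem}\label{lem:five}
For $s\in\{-1,1\}^5$ put $V=(s_1+s_2)/2$, $V'=(s_3+s_4)/2$ and $Z=s_5$. There is a real function $F$ on $\{-1,1\}^5$ such that
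\begin{enumerate}
\item $(2V+V'+Z)F=0$,
\item $F=V-2V'+R$, where $R$ is a linear combination of products of three or five distinct coordinates.
\end{enumerate}
\end{lem}
\begin{proof}
Define
$$
F=\begin{cases}
\pm8&\text{if }(V,V',Z)=\pm(1,-1,-1),\\
\mp4&\text{if }(V,V',Z)=\pm(0,1,-1),\\
0&\text{otherwise.}
\end{cases}
$$
Then (1) holds. As $F$ is odd, its Walsh expansion has only terms of odd degree. For the uniform measure, the values $(1,-1,-1)$ and $(0,1,-1)$ have probabilities $1/32$ and $1/16$. By symmetry,
\begin{align*}
\E(Fs_1)=\E(Fs_2)=\E(FV)&=2\cdot\tfrac8{32}=\tfrac12,\\
\E(Fs_3)=\E(Fs_4)=\E(FV')&=2\big(-\tfrac8{32}-\tfrac4{16}\big)=-1,\\
\E(Fs_5)=\E(FZ)&=2\big(-\tfrac8{32}+\tfrac4{16}\big)=0.
\end{align*}
So the linear part of $F$ is $V-2V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Fix $k_0$ so large that the preceding results hold for $k\ge k_0-1$. For each $k\ge k_0$ choose patterns $\sigma_k,\sigma_k'$ of type $(k,W^k)$ and a pattern $Z_k$ of type $(k,\tilde W^k)$, all of them independent. Put $V_k=(\sigma_k+\sigma_k')/2$ and
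\begin{equation}\label{eq:u}
u=\sum_{k\ge k_0}\big(2^{-k}V_k+2^{-k-1}Z_k\big).
\end{equation}
By \eqref{eq:L} and Proposition~\ref{prop:estimates}(1), the expected $A(\Gamma)$-norm of the $k$'th term is $\lesssim L_k^{-\kappa}$. Since $L_k$ grows geometrically, the series almost surely converges absolutely in $A(\Gamma)$. By Lemma~\ref{lem:support},
\begin{equation}\label{eq:u-on-S}
u=2^{-k-1}(2V_k+V_{k+1}+Z_k)\qquad\text{on }S_k.
\end{equation}

On $S_k$ the five functions $\sigma_k,\sigma_k',\sigma_{k+1},\sigma'_{k+1},Z_k$ take the values $\pm1$. With $F$ and $R$ from Lemma~\ref{lem:five}, define functions supported in $S_k$ by
\begin{align*}
f_k&=2^kF(\sigma_k,\sigma_k',\sigma_{k+1},\sigma'_{k+1},Z_k)\,\mu_k,\\
r_k&=2^kR(\sigma_k,\sigma_k',\sigma_{k+1},\sigma'_{k+1},Z_k)\,\mu_k.
\end{align*}
Then Lemma~\ref{lem:five} and \eqref{eq:u-on-S} give
\begin{equation}\label{eq:fk}
f_ku=0,\qquad f_k=2^kV_k\mu_k-2^{k+1}V_{k+1}\mu_k+r_k.
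\end{equation}
For $K>k_0$ put
\begin{equation}\label{eq:first}
\Phi_K=\sum_{k=k_0}^{K-1}f_k+2^KV_K\mu_K.
\end{equation}
Regrouping the terms by means of \eqref{eq:fk}, we get
\begin{equation}\label{eq:second}
\Phi_K=2^{k_0}V_{k_0}\mu_{k_0}+\sum_{k=k_0+1}^{K}2^kV_k(\mu_k-\mu_{k-1})+\sum_{k=k_0}^{K-1}r_k.
\end{equation}
Among the five patterns in $r_k$, at most two have the same type. So each monomial of $R$ involves at least two types. Parts (2) and (3) of Proposition~\ref{prop:estimates} now give
$$
\E\|\lambda(2^kV_k(\mu_k-\mu_{k-1}))\|\lesssim L_k^{\kappa-\delta/6}=L_k^{-\kappa},\qquad\E\|\lambda(r_k)\|\lesssim L_k^{\kappa-1/3}.
$$
Both bounds are summable. By \eqref{eq:second}, $\lambda(\Phi_K)$ almost surely converges in norm to an element $T\in C^*_r(\Gamma)$.

Norm convergence implies pointwise convergence of Fourier coefficients. Since the sets $S_k$ are disjoint, \eqref{eq:first} shows that $\hat T=\sum_kf_k$ pointwise. Hence $\hat Tu=0$ by \eqref{eq:fk}.

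Finally, \eqref{eq:u-on-S}, \eqref{eq:fk} and \eqref{eq:first} give
$$
\la\lambda(\Phi_K),u\ra=\sum_{g\in S_K}\mu_K(g)V_K(g)\Big(V_K(g)+\tfrac12V_{K+1}(g)+\tfrac12Z_K(g)\Big).
$$
This random variable is bounded by $2$ in absolute value. At a fixed $g\in S_K$, the five patterns involved are independent uniform signs. Thus $V_K(g)^2$ has expectation $1/2$, and the two mixed terms have expectation $0$. By dominated convergence,
$$
\E\la T,u\ra=\lim_{K\to\infty}\E\la\lambda(\Phi_K),u\ra=\frac12.
$$
So there is a choice of signs for which both series converge and $\la T,u\ra\ne0$. A scalar multiple of $T$ then satisfies \eqref{eq:main}.
\end{proof}

\section{The general case}\label{sec:general}

As in \cite{HL1} and \cite{HKn}, we reduce to rank two by the following fact \cite[Proposition~I.1.6.2]{Mar}. Let $\mathbb K$ be $\Q$ or $\R$. A connected almost $\mathbb K$-simple algebraic group of $\mathbb K$-rank at least two contains a $\mathbb K$-subgroup whose simply connected covering is $\mathbb K$-isomorphic to $\SL(3)$ or $\Sp(2)$. In particular, a real simple Lie algebra of real rank at least two contains $\mf{sl}(3,\R)$ or $\mf{sp}(2,\R)$.

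\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose a $\Q$-subgroup as above, and let $G$ be the identity component of its group of real points. In a faithful rational representation of the ambient group, the Chevalley root vectors $X_i$ are nilpotent rational matrices. For a suitable $q$, all the elements $\exp(qX_i)$ therefore belong to the arithmetic group $\Gamma$, so $\Gamma_q\subseteq\Gamma$. Take $T$ and $u$ from Theorem~\ref{thm:core}, regard $T$ as an element of $C^*_r(\Gamma)$, and extend $u$ by zero. Then \eqref{eq:main} still holds.
\end{proof}

\begin{prop}\label{prop:lie}
A connected Lie group $G$ whose Lie algebra $\mf g$ contains $\mf{sl}(3,\R)$ or $\mf{sp}(2,\R)$ does not satisfy \Dinf.
\end{prop}
\begin{proof}
If $\mf g$ is one of these two algebras, then $G$ contains the discrete group $\Gamma_q$, and we apply Theorem~\ref{thm:core} and Lemma~\ref{lem:perm}(2).

In general, let $H$ be the analytic subgroup corresponding to such a subalgebra. It need not be closed. The group $Z=H\cap\ker\Ad_G$ is central in $G$. It lies in the center of $H$, so it has a cyclic subgroup of finite index. A semisimple analytic subgroup of $\GL(\mf g)$ is closed, so $\Ad_G$ is a covering map from $H$ onto a closed subgroup of $\GL(\mf g)$. Consequently, a sequence in $H$ which converges in $G$ can be written as $z_mh_m$, where $z_m\in Z$ and $(h_m)$ converges in $H$. This shows that $\overline H=\overline ZH$.

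By Weil's lemma \cite[Theorem~9.1]{HR}, either $Z$ is closed or $\overline Z$ is compact. In the first case $H$ is closed. In the second case $H$ maps onto $\overline H/\overline Z$ with central kernel, so $\overline H/\overline Z$ is a connected Lie group with the same Lie algebra as $H$. In both cases the result follows from the first paragraph and Lemma~\ref{lem:perm}(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In real rank at most one the group is weakly amenable (see \cite{CH}, \cite{Ha}). It therefore has the AP \cite[Theorem~1.12]{HKr} and satisfies \Dinf. In higher rank, Proposition~\ref{prop:lie} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
One implication is Lemma~\ref{lem:perm}(1). Suppose that $G$ is almost connected and satisfies \Dinf. By the Gleason--Yamabe theorem, its identity component $G_0$ has a compact normal subgroup $K$ such that $G_0/K$ is a Lie group. This Lie group satisfies \Dinf{} by Lemma~\ref{lem:perm}(2). By Proposition~\ref{prop:lie}, every simple factor of its Levi subalgebra has real rank at most one. By \cite{HKL}, a connected Lie group with this property has the AP. The AP is stable under extensions \cite[Theorem~1.15]{HKr}, and $K$ and $G/G_0$ are compact. Hence $G$ has the AP.
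\end{proof}

\begin{rem}
The Fourier series of $T$ converges to $T$ in $L^2(L(\Gamma))$. However, the obstruction already appears in $L^p(L(\Gamma))$ for some finite $p$. Under the identification of $A(\Gamma)$ with $L^1(L(\Gamma))$, the $k$'th term of \eqref{eq:u} has expected $L^1$-norm $\lesssim L_k^{-\kappa}$. Its $L^2$-norm is at most $L_k^C$, since a pattern is bounded by $1$ and has support of size polynomial in $L_k$. By H\"older's inequality, the series almost surely converges in $L^{p'}(L(\Gamma))$ for some $p'>1$. For the conjugate exponent $p<\infty$, the operator $T$ is then outside the $L^p$-closed span of $\{\lambda(g)\mid\hat T(g)\ne0\}$.
\end{rem}

\begin{rem}
The construction uses unipotent subgroups of $\Gamma$, and it says nothing about cocompact lattices in $\SL(3,\R)$. We do not know whether these satisfy \Dinf. If one of them does, then \Dinf{} is strictly weaker than the AP for discrete groups.

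The AP has two other well known consequences which involve only scalar coefficients. One is the invariant translation approximation property (see \cite{HLB} for a recent application). The other is the weak$^*$-density of the span of the translations in the algebra of convolution operators on $L^p(G)$. Our method does not decide whether these hold for $\SL(3,\Z)$.
\end{rem}

\end{document}
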